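\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm, hyperref}

\title[Indefinite four-manifolds]{Generalized complex structures on indefinite four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sym}{\operatorname{Sym}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\maketitle

A closed oriented four-manifold whose intersection form is indefinite of rank at least three is shown to carry a generalized complex structure whenever it carries an almost-complex one. The twisting three-form and the number of type change loci can be prescribed freely.

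\section{Introduction}

Every generalized complex manifold, in the sense of Hitchin \cite{Hi} and Gualtieri \cite{Gu}, is almost-complex. Cavalcanti and Gualtieri \cite{CG1, CG2} proved the converse for $m\mathbb{CP}^2\# n\overline{\mathbb{CP}^2}$. Torres \cite{To} proved it for $m(S^2\times S^2)$ and several other connected sums, produced structures with more than one type change locus, and asked for sufficient conditions for existence in dimension four. Arbitrarily many loci were obtained by Torres and Yazinski \cite{TY} and by Goto and Hayano \cite{GH}, and further connected sums were treated in \cite{CKW}. All of these structures are \emph{stable}. Their type changes along tori, or can be made to after a deformation, and they are related by surgery to closed symplectic manifolds (see \cite[Theorem 3.35]{CG3} and \cite{CW}).

Here the type is allowed to change along a multiple curve of high genus. This removes every hypothesis on the fundamental group and on the smooth structure.

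\begin{theorem}\label{main}
Let $M$ be a closed connected oriented smooth $4$-manifold whose intersection form is indefinite of rank at least three. Then $M$ admits a generalized complex structure inducing its orientation if and only if it admits such an almost-complex structure, that is, if and only if $b^+-b_1$ is odd.

In that case, for every closed $3$-form $H$ and every $n\geq 1$, there is an $H$-twisted generalized complex structure on $M$ with exactly $n$ type change loci: one surface of genus at least two, and $n-1$ tori.
\end{theorem}

The following are special cases.
\begin{itemize}
\item For any closed oriented $N$ with $b_2(N)>0$, the sum $N\#(S^2\times S^2)$ is generalized complex if and only if it is almost-complex. Taking $N=(m-1)(S^2\times S^2)$ gives the connected sum theorem of \cite{To} for $m\geq 2$, with any number of loci.
\item Every smooth manifold homeomorphic to $\mathbb{CP}^2\# k\overline{\mathbb{CP}^2}$ with $k\geq 2$, or to a connected sum of an odd number of $K3$ surfaces, is generalized complex.
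\item Every almost-complex $4$-manifold with $b^+>0$ becomes generalized complex after two blow-ups.
\end{itemize}
The theorem leaves out definite forms and the case $b^+=b^-=1$, and the structures it provides are not stable.

The proof produces a near-symplectic form whose zero circles all lie on one surface $C$, where they bound annuli. If $C\cdot C$ is $-1$ or $-2$, the zeros can be traded for a pole along $C$. The first such form is built with overtwisted contact structures, following Gay and Kirby \cite{GK}, who also suggested looking for symplectic annuli between zero circles. The surface $C$ is closed up by a symplectic hat in the sense of Etnyre and Golla \cite{EG}. This gives no control on $C\cdot C$, and the rest of the paper is spent on gaining that control.

Section \ref{S2} passes from near-symplectic forms to generalized complex structures. Section \ref{S3} collects local constructions and the results quoted from contact topology. An extension theorem is proved in Section \ref{S4} and is used in Section \ref{S5} to make building blocks. These are assembled in Section \ref{S6}, and Section \ref{S7} contains two questions.

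\section{Twisted generalized complex structures}\label{S2}

We use the description by forms \cite{Gu}. An $H$-twisted generalized complex structure is a complex line bundle locally generated by pure spinors $\rho$ with $(\rho,\overline\rho)\neq 0$ and $d\rho+H\wedge\rho=(X+\xi)\cdot\rho$. Integrability is the vanishing of a tensor, so it can be checked on a dense set. If $\omega$ is symplectic and $\gamma$ is a real $2$-form, then $e^{\gamma+i\omega}$ is an example with $H=-d\gamma$. Only the cohomology class of $H$ matters for existence. For a generically symplectic structure, the \emph{type change loci} are the components of the zero set of the degree zero part of $\rho$.

\begin{definition}
A \emph{pleated structure} on a compact oriented $4$-manifold consists of a closed $2$-form $\omega$ and a properly immersed compact oriented surface $C$ with the following properties.
\begin{enumerate}
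\item We have $\omega^2>0$ away from a finite union $Z\subset C$ of interior circles. Near each of these there are coordinates $(t,z,re^{i\theta})\in S^1\times\R\times\C$ and a constant $\kappa>0$ with $C=\{r=0\}$ and
\begin{equation}\label{model}
\omega=dp\wedge dt+dq\wedge d\theta,\qquad p=z^2-r^2/2,\quad q=\kappa zr^2 .
\end{equation}
\item The surface $C-Z$ is symplectic. Let $C_+$ (resp. $C_-$) be the closure of the part where $\omega$ agrees (resp. disagrees) with the orientation of $C$.
\item The surface $C_-$ is a nonempty disjoint union of embedded annuli. The double points of $C$ avoid $Z$, and they are transverse and positive for the symplectic orientations of the sheets.
\end{enumerate}
A double point is a \emph{node} if both sheets lie in $C_+$, and a \emph{crossing} otherwise.
\end{definition}

In the model $\omega|_C=2z\,dz\wedge dt$, so $C_+$ and $C_-$ meet along $Z$. We freely use the symplectic neighborhood theorem, and the facts that a positive double point of a symplectic surface can be made orthogonal and can be resolved \cite{Go, EG}.

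\begin{proposition}\label{convert}
Let $(\omega,C)$ be a pleated structure on a closed connected manifold $M$, with $C$ embedded and of genus $g\geq 2$. Suppose that $C_+$ is connected, $H_1(C_+;\R)\to H_1(M;\R)$ is onto, $\int_C\omega>0$, and $C\cdot C\in\{-1,-2\}$. Then for all $H$ and $n\geq1$ there is an $H$-twisted generalized complex structure on $M$ whose type change loci are $C$ and $n-1$ tori.
\end{proposition}

\begin{proof}
\emph{Straightening.} Since $\int_C\omega>0$, the annuli of $C_-$ can be enlarged by collars in $C_+$ to disjoint annuli $A_i$ with $\int_{A_i}\omega>0$. The torus actions of the models at the two zero circles in $A_i$ extend, after a change of basis at one of them, to a neighborhood $A_i\times D^2$. There $\omega=dp\wedge dt+dq\wedge d\theta$, where $p,q$ are functions of $(z,s)\in[0,1]\times[0,s_0]$, $s=r^2$, and $q(z,0)=0$. We have $p(1,0)>p(0,0)$, and $p_z,q_s>0$ near both ends of the edge $s=0$.

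Change $p$ and $q$ on a compact subset of $(0,1)\times[0,s_0)$, keeping $q(z,0)=0$, so that $p_z,q_s>0$ along the whole edge. For the new closed form $\tilde\omega$ the surface $C$ is symplectic. Moreover $\tilde\omega^2>0$ except over compact subsets of the interiors of closed discs $K_i\subset(0,1)\times(0,s_0)$.

\emph{The pole.} Put $m=(2g-2)/|C\cdot C|$. Choose a complex structure on $C$ and a holomorphic line bundle $L$ with $L^m\cong TC$. A neighborhood of $C$, disjoint from the sets $K_i\times T^2$, can be identified with a neighborhood of the zero section of $L$ on which $\tilde\omega$ is K\"ahler. In local coordinates $(x,w)$, where $w$ refers to a frame whose $m$-th power is $\partial_x$, the form $w^{-m}dx$ is globally defined. For a holomorphic $1$-form $\eta$ on $C$, so is
\[
\Theta=d(w^{-m}dx)+\eta\wedge dw/w .
\]
Near $C$ this is a holomorphic unit times $w^{-m-1}dx\wedge dw$.

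For each $i$ there is a loop in $C$ that crosses $A_i$ once and misses the other annuli. Adding a real cycle in $C_+$ makes it null-homologous in $M$. Choose $\eta$ so that $\Re\eta$ is Poincar\'e dual to the sum of these cycles. The residue of $\Im\Theta$ along $C$ is $2\pi[\Re\eta]$, whose Gysin image in $H^3(M;\R)$ vanishes. Hence $\Im\Theta$ extends from a punctured neighborhood of $C$ to a closed form $\Phi$ on $M-C$. The periods of $\Re\eta$ on the cores of the $A_i$ are nonzero. After adding an exact form we may therefore assume that $\Phi=b_i\,dt\wedge d\theta$ on $K_i\times T^2$, with constants $b_i\neq0$.

Let $\varsigma$ be pulled back from a $2$-form supported in $\bigcup K_i$, with $\Phi\wedge\varsigma\geq 0$, and with strict inequality wherever $\tilde\omega^2\leq0$. Set
\[
\omega'=\tilde\omega+\epsilon\Phi+k\varsigma .
\]
Near $C$ we have $\omega'^2=\tilde\omega^2+\frac12\epsilon^2\Theta\wedge\overline\Theta>0$ for every $\epsilon$. On $K_i\times T^2$ we have $\omega'^2=\tilde\omega^2+2\epsilon k\,\Phi\wedge\varsigma$. Taking first $\epsilon$ small and then $k$ large makes $\omega'$ symplectic on $M-C$.

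Choose a real $2$-form $\gamma$ on $M-C$ that equals $\epsilon\Re\Theta$ near $C$. There
\[
w^{m+1}e^{\gamma+i\omega'}=w^{m+1}e^{i\tilde\omega}+\epsilon w^{m+1}\Theta ,
\]
which is smooth and is a nonzero multiple of $dx\wedge dw$ along $C$. So $e^{\gamma+i\omega'}$ extends to a generalized complex structure on $M$, twisted by $-d\gamma$, whose only type change locus is $C$.

\emph{More loci.} Take $n-1$ orbits $T_j$ over the interior of $K_1$. They are symplectic tori, and have K\"ahler product neighborhoods $T_j\times D^2$ in the framing given by nearby orbits. Let $\Theta_j=\eta_j\wedge dw/w$, where $\eta_j$ is holomorphic and $\Re\eta_j$ is dual to the $\theta$-circle. The push-off of this circle is a meridian of $C$. Since $C\cdot C\neq0$, it bounds a rational chain that avoids $C$ and all the tori. Hence $\Im\Theta_j$ extends to a closed form on $M-T_j$ that vanishes near the other loci. Add small multiples of these forms to $\omega'$, and adjust $\gamma$ near $T_j$ as before. The same computation with $m=0$ applies.

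\emph{The twisting.} Let $\beta$ be a closed real $1$-form on $C$, let $\nabla$ be the Chern connection of a metric on $L$, and put $r=|w|$. The form $\Psi=-i\beta\wedge\nabla w/w$ is closed. It satisfies $\Theta\wedge\Psi=\Psi^2=0$ and $\Im\Psi=d(\log r\,\beta)$. Cutting off $\log r$ in a very thin neighborhood of $C$ gives an exact form of size $O(|\log r|/r)$. Since $|\Theta|\sim r^{-m-1}$, adding it to $\omega'$ preserves nondegeneracy. Add a cut-off of $\Re\Psi$ to $\gamma$.

Near $C$ the spinor gains the term $w^{m+1}\Psi\wedge e^{i\tilde\omega}$, which is smooth and vanishes on $C$. The twisting class changes by $\pm2\pi$ times the Gysin image of $[\beta]$. This is an arbitrary class, because $H_1(C;\R)\to H_1(M;\R)$ is onto.
\end{proof}

\section{Tools and techniques of construction}\label{S3}

\subsection{Double points}
Let $(\omega,C)$ be a pleated structure on a closed manifold, and suppose that the abstract surface $C_+$ has $c$ components. The \emph{surplus} is the number of nodes, minus the number of crossings, minus $c-1$.

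\begin{lemma}\label{surplus}
If the image of $C_+$ is connected and the surplus is nonnegative, then $C$ can be replaced by a homologous embedded surface with $C_+$ connected. Only small discs are removed from the old $C_+$.
\end{lemma}

\begin{proof}
Resolve $c-1$ nodes to make $C_+$ connected. Join a crossing to a node by an arc in $C$ that starts in $C_-$ and crosses $Z$ once. The rotation in $\theta$ extends to a Hamiltonian circle action near the arc which fixes $C$, and we may assume that the two transverse sheets are invariant normal discs. Over the arc there are coordinates $(z,re^{i\theta})$ in which the moment map is $q=zr^2$, with $z<0$ on $C_-$.

Consider the curve in the $(z,r)$-plane that runs inward along the first sheet to a small radius $r_0$, follows the arc at $r=r_0$, and runs outward along the second sheet. Round its corners so that $q$ is strictly increasing. On the surface obtained by rotating this curve, $\omega$ restricts to $dq\wedge d\theta$. So tubing the two sheets keeps $C_+$ symplectic, and it removes one crossing and one node. Repeat this, and then resolve the remaining nodes.
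\end{proof}

\begin{lemma}\label{absorb}
Suppose that $\omega$ tames the standard structure of $\C^2$ near $0$, and that two symplectic sheets $\{w=0\}$ and $\{w=\lambda\overline u\}$, $\lambda>0$, meet negatively there. Then the union of $\{w=0\}$ and $\{u=0\}$ has a symplectic resolution that is disjoint from $\{w=\lambda\overline u\}$ near $0$.
\end{lemma}

\begin{proof}
Take $uw=-\epsilon\chi$, where $\chi\geq0$ is a cut-off function equal to $1$ near $0$. On the second sheet $uw=\lambda|u|^2$.
\end{proof}

\subsection{Two cobordisms}\label{cob}
The first is the \emph{Lutz cobordism} of \cite{GK}, in the toric form of \cite{GSy}. A transverse knot has a neighborhood with contact form $dt+\rho\,d\theta$, $\rho\leq\delta$. A piece of the symplectization over it is the toric manifold over the wedge $\{1\leq p\leq3,\ 0\leq q\leq\delta p\}$, with Liouville form $p\,dt+q\,d\theta$. Glue the half disc $\{q\leq0,\ p^2+q^2\leq9\}$ to the wedge along $\{q=0,\ 2\leq p\leq3\}$. Collapse the $\theta$-circles over both sides of the remaining slit.

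The map $(z,r)\mapsto(p,q)$ of (\ref{model}) takes a half plane onto a slit plane. So, after reversing $p$ and $t$, the neighborhood of $(2,0)$ is that model. The result is a product cobordism whose upper boundary is convex and overtwisted. The cylinder over the knot contains one zero circle and ends on a transverse knot. If it enters as part of $C_-$, it leaves as part of $C_+$.

The second is the \emph{round handle} (cf. \cite{ADK}). Let $p$ be a Morse function with one critical point on the elementary cobordism from $S^2$ to $T^2$. We need a closed $2$-form $\sigma$ that is positive on the level sets and standard near the critical point, and we follow Calabi \cite{Ca}. Start with an exact cut-off of the standard form. Every regular point lies on an arc from bottom to top along which $p$ increases. Add large multiples of Thom forms of finitely many such arcs.

Now remove a thin tube of characteristics of $\sigma$ running from bottom to top. What remains is a cobordism $Q$ from a disc to a one-holed torus, with $(p,\sigma)$ a product near its boundary. The form $dp\wedge dt+\sigma$ on $S^1\times Q$ is pleated, where $C_\pm$ are $S^1$ times the two arcs descending from the critical point. Both $p$ and $\sigma$ can be rescaled.

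\subsection{Almost-complex structures}\label{formal}
An almost-complex structure up to homotopy is a $\mathrm{spin}^c$ structure together with a nowhere zero positive spinor. Let $P$ be a properly immersed symplectic surface in a connected symplectic $4$-manifold with canonical bundle $K$. Let $\delta(P)$ be its algebraic number of double points. Let $s$ be a section of a line bundle $\mathcal L$ that cuts out $P$.

Consider the section $(\overline s,v)$ of $\mathcal L^{-1}\oplus K^{-1}\mathcal L^{-1}$, with $v$ supported near $P$. Away from the double points, $K^{-1}\mathcal L^{-1}$ restricts to $TP$, and we take $v$ tangent to $\partial P$ along the boundary. By adjunction $v$ has $\chi(P)-2\delta(P)$ zeros on $P$, counted with sign. If this number vanishes, the zeros of $(\overline s,v)$ cancel. We obtain an almost-complex structure $J_P$ with
\[
c_1(J_P)=c_1(\omega)-2\,PD[P].
\]

For a pleated structure, apply this to $P=C_-$ away from $Z$, with $v$ nowhere zero on $C_-$ and $t$-invariant near $Z$. \emph{The result extends $t$-invariantly across $Z$.} Indeed, a sphere linking a zero circle is homologous to the difference of two level sets of $p$, namely two discs and an annulus. So $c_1(\omega)$ takes the value $2$ on it, while $C_-$ meets it once. Hence $c_1(J_{C_-})$ vanishes on the sphere, and this is the only obstruction to an invariant extension.

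\subsection{Results from contact topology}
\begin{itemize}
\item[(T1)] Overtwisted contact structures on a closed $3$-manifold that are homotopic as plane fields are isotopic \cite{El}.
\item[(T2)] Let $W$ be an almost-complex $4$-dimensional cobordism built from $1$- and $2$-handles, whose complex tangencies on the lower boundary form an overtwisted contact structure. Then the almost-complex structure is homotopic, relative to the lower boundary, to a Weinstein structure whose upper boundary is overtwisted \cite[Theorem 13.2]{CE}.
\item[(T3)] A nonseparating curve in a page of a supporting open book has a Legendrian representative whose contact framing is the page framing. Contact $(+1)$-surgery on a stabilized Legendrian knot gives an overtwisted manifold, and the reversed trace of the surgery is a Weinstein cobordism \cite{DGS, OS}.
\item[(T4)] Every transverse link is transversely isotopic to a closed braid in a given supporting open book. A closed braid determines its transverse isotopy class, which positive stabilizations preserve \cite{Pa}.
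\item[(T5)] The trace of a transverse isotopy is symplectic in a long enough piece of the symplectization. Symplectic cobordisms of transverse links can be glued along transversely isotopic ends \cite[Section 2]{EG}.
\end{itemize}

\section{An extension theorem}\label{S4}

\subsection{Caps}
A \emph{configuration} is a compact connected oriented surface $\D$ in an oriented $4$-manifold, subject to two conditions. It is smooth except at finitely many points, where it is a reduced holomorphic curve in an oriented chart. Each of its irreducible components satisfies $\D_i\cdot\D>0$. A regular neighborhood $U$ of $\D$ is called a \emph{cap}.

Blow up $\D_i\cdot\D$ smooth points of each $\D_i$, and call the exceptional spheres $E_j$. The proper transform of $\D$ is then the central fiber of a map $\zeta\colon N\to D^2$ that is holomorphic near the singular points and a submersion elsewhere. The discs $E_j\cap N$ are sections, and the blow-up of $U$ is the union of $N$ with neighborhoods of the $E_j$. Thus $Y=-\partial U$ has an open book whose pages are punctured fibers of $\zeta$. Let $\xi$ be the contact structure it supports.

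We also allow \emph{twisted caps}. Let $G\subset\D$ be a subsurface with connected boundary that avoids the singular and blown-up points. Let $\psi$ be an area-preserving map of $G$ that is the identity near $\partial G$ and near curves generating $H_1(G)$. Replace $G\times D^2\subset N$ by the product of the mapping torus of $\psi$ with the interval $0<|\zeta|\leq1$. This may be done on several disjoint subsurfaces. A twisted cap is noncompact, since $G\times0$ is missing.

\begin{lemma}\label{hat}
Let $L\subset(Y,\xi)$ be a nonempty null-homologous transverse link. Then $U$ has a symplectic form with concave boundary $(Y,\xi)$, and a connected embedded symplectic surface that caps off $L$, with the following properties.

After an isotopy $\D$ is symplectic. The form is a multiple of the Euclidean one near the singular points, and is a suspension form on the twisted parts. The surface meets every component of $\D$, always positively and transversely and at smooth untwisted points.
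\end{lemma}

\begin{proof}
By (T4) we regard $L$ as a closed braid in $\partial N$. In the complement of the binding it is homologous to a sum $\sum n_j\mu_j$ of meridians. After positive stabilizations all $n_j\geq1$, and $n=\sum n_j$ exceeds twice the genus of the regular fiber $\Sigma$.

Over $|\zeta|\leq1/2$ take $n_j$ sections parallel to each $E_j$. Their boundary is homologous to $L$ in the mapping torus. Since $\pi_1(\Sym^n\Sigma)=H_1(\Sigma)$, the two braids are joined by a section of the bundle of symmetric products over $1/2\leq|\zeta|\leq1$. Generically this section meets certain irreducible hypersurfaces transversely: the discriminant, and for each $j$ the divisors containing the point of $E_j$.

A generic pencil of degree $n$ on $\Sigma$ is a sphere that meets all these hypersurfaces, positively and transversely. Deleting a small disc around one intersection point leaves a disc with only positive intersections, whose boundary is a negative meridian. Use such discs to remove all negative intersections of the section, and then insert the whole sphere once more. We obtain a connected embedded surface in $N$ with boundary $L$. It has only positive branch points over $D^2$, and it meets the $E_j$ positively.

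The symplectic form is built as in \cite{TW, El2}. After shrinking $N$ there is a closed $2$-form $\eta$ that is positive on the fibers, Euclidean near the singular points, and a product over each $G$. We choose it in the class $2\pi\sum PD[E_j]$, and standard near the sections. Then $\eta=d\alpha$ off the $E_j$, with $\alpha=(a-1)\,d\phi$ near $E_j$ in action-angle coordinates $(a,\phi)$ on the fiber. On a twisted part use the suspension of the area form. It has a primitive matching $\alpha$ near $\partial G$, by the hypothesis on $\psi$.

Write $\zeta=\sqrt\rho\,e^{i\theta}$ and put
\[
\lambda=\alpha+(k\rho-k')\,d\theta .
\]
For large $k$ the form $d\lambda$ extends to a symplectic form on $N$, and our surface and the sections are symplectic. For $k'\gg k$ the boundary $\partial N$ is concave away from the sections, and $L$ is a transverse link in it.

Near $E_j$ the structure is toric, with moment coordinates $p=a-1$ and $q=k\rho-k'$. Extend the moment image by a thin strip along the edge $p=-1$, up to the line $q=p$. Over that line collapse the orbits of $\partial_\phi-\partial_\theta$. This completes $E_j$ to a symplectic $(-1)$-sphere. Choose the new boundary curve so that $p$ strictly decreases and $q$ does not decrease along it. As $p,q<0$, the curve is transverse to the radial Liouville field, and $d\lambda$ is positive on the pages. So the boundary is concave, and its contact structure is supported by the open book.

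Finally blow down the $E_j$ symplectically, perturb the resulting ordinary multiple points, and resolve the nodes of the surface. Near a singular point of $\D$ the term $k\,d\rho\wedge d\theta$ has a K\"ahler potential vanishing to fourth order. Cutting off this potential makes the form Euclidean there.
\end{proof}

The almost-complex structure of a cap is determined up to homotopy by the adjunction formula on the components $\D_i$. This is because an untwisted $U$ retracts onto a $2$-complex with torsion-free $H^2$.

\subsection{Extending a pleated structure}
A \emph{seed} is a compact connected symplectic $4$-manifold $X_0$ that weakly fills a connected contact manifold, together with disjoint embedded symplectic surfaces $P_+$ and $P_-$. Each component of $P_\pm$ has nonempty, positively transverse boundary, and $P_-$ is a nonempty union of annuli. The \emph{ball seed} is $B^4$ with $P_+$ empty and $P_-=\{uw=\epsilon\}$.

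\begin{theorem}\label{extend}
Let $X=X_0\cup W\cup U$, where $X_0$ is a seed, $U$ is a possibly twisted cap, and $W$ is a cobordism from $\partial X_0$ to $Y$. Assume the following.
\begin{enumerate}
\item[(i)] $W$ is built from $1$- and $2$-handles. The belt circle of the last handle is nonseparating in a one-holed torus of a page on which the monodromy is the identity, and the cocore induces the page framing.
\item[(ii)] The structure $J_{P_-}$ on $X_0$ and the almost-complex structure of $U$ extend together over $W$.
\item[(iii)] A class $z\in H_2(X_0\cup W)$ restricts to $[P_+]-[P_-]\in H_2(X_0,\partial X_0)$, and the symplectic class of $X_0$ extends to a class on $X_0\cup W$ that vanishes on $Y$.
\end{enumerate}
Then the seed extends to a pleated structure on $X$, with $P_\pm\subset C_\pm$, $C$ embedded and $C_+$ connected. On $U$ it is as in Lemma \ref{hat}, and $C_-$ is disjoint from $U$. The class $[C]-z$ comes from $H_2(U)$.
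\end{theorem}

For the ball seed (iii) holds with $z=0$.

\begin{proof}
We first build the structure outside $X_0$. Start with a piece of the symplectization of $\partial X_0$, containing the cylinders over $\partial P_\pm$. Apply the Lutz cobordism to every component of $\partial P_-$. The new boundary is overtwisted, and only sheets of $C_+$ reach it. By Section \ref{formal} and (ii), the rest of $W$ has an almost-complex structure $J$ inducing the contact structures at both ends.

Write this cobordism as $W'\cup h$, where $h$ is the last handle. Make its belt circle Legendrian on the page and stabilize it once. The cocore framing is now the contact framing plus one. By (T3), $h$ is a Weinstein cobordism from an overtwisted manifold $(Y',\xi')$ to $(Y,\xi)$.

Relative to $Y$, this structure differs from $J|_h$ by an integer, and we can make that integer zero. To do so, take a curve in the one-holed torus that meets the belt circle once. It sweeps out a torus in $Y$ of square zero on which $c_1(J)$ vanishes. Twisting the $\mathrm{spin}^c$ structure by a push-off of this torus changes the integer by $\pm1$, and it does not change the obstruction to a nowhere zero spinor. Now (T2) and (T1) give a Weinstein structure on $W'$ with upper boundary $(Y',\xi')$.

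Carry the transverse link formed by the sheets of $C_+$ upward by the Liouville flow. Generically it misses the attaching spheres, and it sweeps out a symplectic surface. Just below a $2$-handle, an arc of the link can be brought by a transverse isotopy to either side of the attaching circle in a Darboux ball, and then translated across it. By (T5) this keeps the surface symplectic. It changes the relative class by the cocore, with either sign.

The cocores generate $H_2(W,Y)$. Treating the $2$-handles in order, we can therefore make the surface, together with $P_\pm$, represent $z$ in $H_2(X_0\cup W,Y)$. Its boundary is then null-homologous in $Y$. Close up with Lemma \ref{hat} and (T5), and call the resulting form $\omega_1$.

It remains to attach the weak filling. By (iii) its form extends to a closed form $\eta$ that vanishes on $U$ and near the zero circles. Take a thin inner collar $\partial X_0\times[-1,0]$ in which $P_\pm$ are cylinders and $\eta\wedge ds\wedge\lambda>0$, where $\lambda$ is the contact form induced by $\omega_1$. Use $\eta+k\omega_1$ outside $X_0$, and $\eta+d(f(s)\lambda)$ on the collar. Here $f$ is nondecreasing, vanishes near $-1$, and equals $ke^s$ near $0$.

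The square of the collar form is
\[
\eta^2+2f'\eta\wedge ds\wedge\lambda+2f\eta\wedge d\lambda+2ff'ds\wedge\lambda\wedge d\lambda .
\]
This is positive provided $f'$ is large wherever $f$ is not small. For large $k$ such an $f$ exists, and all the sheets are symplectic.
\end{proof}

Condition (i) is achieved by adding tubes, as in \cite{GK}.

\begin{lemma}\label{tubes}
Suppose that $W$ is built from $1$-, $2$- and $3$-handles, with $k$ handles of index $3$. Add more than $k$ suitable tubes to one component of $\D$, and any number of trivial tubes to the others. Then the new complement satisfies (i).
\end{lemma}

\begin{proof}
Slide the ends of the cocores of the $3$-handles onto the chosen component, and add oriented tubes along these arcs. A neighborhood of a surface together with an arc is a neighborhood of the tubed surface together with a $2$-handle. So each $3$-handle of $W$ is replaced by a $2$-handle. A trivial tube adds two $2$-handles, whose cocores are compressing discs. Use one of these as the last handle, and choose the trivialization $\zeta$ along the tube so that its boundary lies in a page.
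\end{proof}

\section{Building blocks}\label{S5}

\subsection{Removing topology from $C_-$}
\begin{proposition}\label{block}
Let $R$ be a compact connected oriented surface with nonempty boundary. Let $P\subset R\times\operatorname{int}D^2$ be a union of $n\geq1$ graphs that meet transversely and are disjoint over $\partial R$. Suppose that $n\chi(R)=2\delta(P)$. Then $R\times D^2$ has a pleated structure with $C$ embedded and with the following properties.
\begin{enumerate}
\item The form is a product near the boundary. The ratio of the area of $R$ to that of $D^2$ can be any sufficiently large number.
\item The surface $C_-$ meets the boundary in $\partial P$, and each of these circles is joined to a zero circle by an annulus of $C_-$.
\item The surface $C_+$ meets the boundary in a closed braid over each component of $\partial R$, all of one degree, and in finitely many circles $\{u\}\times\partial D^2$ whose positions are arbitrary. Every component of $C_+$ reaches $\partial R\times D^2$.
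\end{enumerate}
\end{proposition}

We call such a structure a \emph{block}.

\begin{proof}
Work in $R\times S^2$, and let $T=R\times\{\infty\}$. Over the $i$-th boundary circle, $P$ is the suspension of $n$ points under a compactly supported area-preserving map $\psi_i$ of $D^2$. We may assume that $\psi_i$ is the identity on small discs around the points. In $S^2\times I$, replace each small disc times $I$ by the cobordism $Q$ of Section \ref{cob}, and let $V_i$ be the mapping torus of $\psi_i$ on the result.

The manifold $V_i$ is pleated, with $C_-$ ending on $\partial P$. It embeds in $R\times S^2$ as a boundary collar with $n$ trivial round handles attached. Its other end is the mapping torus of $\psi_i$ on a closed surface $\Sigma_i$ of genus $n$.

Let $\Omega$ be the complement of the $V_i$ and of a neighborhood of $T$. Let $\D$ be the plumbing of the $\Sigma_i$ with the capped-off surface $\widehat T$, all of square zero. Twist its cap by $\psi_i$ on the complement in $\Sigma_i$ of a disc around $\widehat T$. This twisted cap fits onto $\partial\Omega$. We apply Theorem \ref{extend} with a ball seed in $\Omega$.

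Drilling a trivial arc out of a $3$-manifold attaches a $1$-handle to it. So $\Omega$ is $R\times D^2$ with round $1$-handles attached, and each of these is a $1$-handle together with a $2$-handle. The cocore of such a $2$-handle compresses a one-holed torus of $\Sigma_i$ within a slice $t=\text{const}$. This gives (i).

For (ii), the hypothesis on $P$ gives the structure $J_P$ on $R\times S^2$. It is the product structure near $T$. Along the boundary it agrees with the structure $J_{C_-}$ of $V_i$. On each round handle both structures are $t$-invariant, and they are homotopic relative to the boundary because the $3$-dimensional slice is a $1$-handle. So $J_P$ can be homotoped to agree with $J_{C_-}$ on the $V_i$. It then matches the cap along $\partial\Omega$.

Make $C_+$ orthogonal to $\D$, and remove thin standard neighborhoods of $\widehat T$ and of the $\Sigma_i$. Glue back suitably scaled copies of the $V_i$, with $T$ deleted. The sheets of $C_+$ that crossed $\Sigma_i$ continue through $V_i$ as constant sheets. The manifold obtained is $R\times D^2$. The gluing parametrizations do not matter, since every diffeomorphism of the boundary of a $1$-handlebody extends \cite{LP}. The degrees in (3) agree because $C$ has the same intersection number with all the spheres.

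Near $\partial R\times D^2$ the form is $\omega_{D^2}+d((s+\mathcal H)dt)$, where $\mathcal H$ is a Hamiltonian for $\psi_i$. Lengthen the collar and cut off $\mathcal H$ slowly. This gives a product form with as much base area as desired, and the $s$-invariant sheets stay symplectic. The points $u$ can be moved by area-preserving maps of $R$.
\end{proof}

A \emph{braided surface} in a disc bundle is an immersed surface whose projection to the base preserves orientation, apart from simple branch points of holomorphic type. Its double points may have either sign. The next lemma is Thurston's argument (see \cite{GS}).

\begin{lemma}\label{insert}
Let $E$ be a disc bundle over a compact surface with area form $\sigma$, and let $\eta$ be a closed $2$-form that is positive on the fibers. Let $R_\alpha\times D^2$ be disjoint subbundles in the interior of $E$. Suppose that their complement contains braided surfaces that end on the boundary braids of given blocks. For large $k$, the form $k\sigma+\eta$ can be changed near the subbundles so that it contains the blocks and the braided surfaces are symplectic. Its restriction to the fibers outside the blocks is unchanged.
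\end{lemma}

\begin{proof}
Trivialize each subbundle by area-preserving maps of the fibers. There $\eta-\omega_{D^2}$ is the differential of a $1$-form that vanishes on the fibers. Subtract the differential of a cut-off of this $1$-form. For large $k$ the resulting form is symplectic, so are the braided surfaces, and the subbundles are products into which the blocks fit.
\end{proof}

\subsection{Producing surplus}
We need one block with an additional family of surfaces.

\begin{proposition}\label{family}
For some $\ell$, the block with $R$ an annulus and $P$ a union of $\ell$ constant graphs can be chosen to contain disjoint connected symplectic surfaces $F_c$, indexed by small $c\in\C$. They miss $C_-$ and $\partial R\times D^2$, and they meet $C_+$ positively and transversely. Near $R\times\partial D^2$ they are given by
\[
u^2=w^8+c .
\]
Here $u$ is a Darboux coordinate on a disc in $R$, and $w$ is a Darboux coordinate on a collar of $\partial D^2$, with $|w|$ decreasing outward.
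\end{proposition}

\begin{proof}
Let $w$ be a coordinate on $S^2$ centered at $\infty$. Choose a small function $f\colon S^2\to\C$ that equals $w^4$ near $w=0$ and has exactly four other zeros, all negative. In the union of the two spheres $u=\pm f$, resolve the four negative double points smoothly. This gives an irreducible surface $F$ of square zero and arithmetic genus $7$. It meets $T$ only at its singular point $u^2=w^8$.

The complement of $F$, $T$ and the seed has a handle decomposition with some number $k$ of $3$-handles, and $k$ does not depend on $\ell$. Choose $\ell$ with $2\ell-8>k$. Add $2\ell-8$ tubes to $F$ as in Lemma \ref{tubes}, so that no $3$-handles remain. Now $F$ has arithmetic genus $2\ell-1$. Since $c_1(J_P)\cdot F=4-4\ell$, it satisfies the adjunction formula.

Repeat the proof of Proposition \ref{block} with $F$ added to $\D$. Then $F$ becomes symplectic, and the form is Euclidean near its singular point. Choose the product neighborhood of $\widehat T$ to extend that chart. Since $F\cdot F=0$, the curves $u^2=w^8+c$ extend outside the chart to disjoint push-offs of $F$. For small $c$ these have the required properties.
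\end{proof}

Fix this block. Let $\ell+r$ be the degree of its positive braids, and put $m_*=\ell+r+1$.

\begin{definition}
A \emph{station} in a pleated structure consists of embedded symplectic products $D\times B$ and $A\times\Delta$ that overlap exactly in $D\times\Delta$. Here $B$ is a closed connected surface, $\Delta\subset B$ is a disc, $A=S^1\times I$, and $D\subset A$ is an arc times $I$. We require that $C$ meet these products only in sheets $D\times\{pt\}$ and $A\times\{pt\}$. At least $\ell$ of the sheets $A\times\{pt\}$ must be essential subannuli of $C_-$, and at least $m_*$ must lie in $C_+$.
\end{definition}

\begin{proposition}\label{gain}
There are constants $g_*$ and $q_*$ with the following property. Suppose that a pleated structure on a closed manifold has a station with $B$ of genus at least $g_*$ and $C\cdot B\in\{0,-1\}$, and that the image of $C_+$ is connected. Then for every $q$ with $q_*\leq q\leq2q_*$, the structure can be changed so that $[C]$ increases by $q[B]$ and the surplus strictly increases.

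The manifold and the class $[\omega]$ are unchanged, the hypotheses persist, and the new $C_+$ contains a parallel copy of $B$.
\end{proposition}

\begin{proof}
We work over half of $A$ and keep the other half as a new station. Moving the sheets within $\Delta$ as a function of the coordinate in $I$ keeps them symplectic. So over a subannulus $R$ we can gather $\ell$ sheets of $C_-$ and $\ell+r$ sheets of $C_+$ into a tiny disc $\Delta'$, in any positions. Replace $R\times\Delta'$ by a scaled copy of the block of Proposition \ref{family}. The annuli of $C_-$ are cut along their cores, so $C_-$ still consists of annuli. The class $[\omega]$ does not change, since $H_2(R\times\Delta')=0$.

Arrange that the $u$-disc and the $k$ circles $\{u\}\times\partial\Delta'$ of $C_+$ lie over $D$. Close up these circles by copies of $B-\Delta'$. Add to $C_+$ two or three further copies of $B$, with at least one on each side of $R$. All these surfaces meet the sheet of $C_+$ that was left uncut, so the image of $C_+$ is connected.

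So far the surplus has dropped by at most a constant $c_*$ that depends only on the block. Indeed, each copy of $B-\Delta'$ contributes $C\cdot B-r$ to the number of nodes minus crossings, each copy of $B$ contributes $C\cdot B$, and the number of new components is bounded.

Fix a large $N\equiv1\pmod 8$. If the genus of $B$ is large enough, then $B-\Delta'$ has a complex structure and a holomorphic map $x$ of degree $8$ onto a disc, with two properties. It equals $w^8$ near the boundary, and it is totally ramified over $N$ distinct small values $-c_1,\dots,-c_N$. To construct it, take as monodromy $N$ copies of an $8$-cycle together with pairs of equal transpositions; each pair raises the genus by one. We may assume that no sheet of $C$ passes through a point where $x=-c_i$.

Extend $F_{c_i}$ over $D\times(B-\Delta')$ by the holomorphic curve $u^2=x+c_i$. This gives $N$ disjoint irreducible symplectic surfaces in the class $2[B]$, which meet all the other sheets positively. Each has one singular point $u^2=y^8$, and we perturb it into four nodes. Adding one of these surfaces to $C_+$ changes the surplus by $4+2\,C\cdot B-1\geq1$.

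Add $N'$ of them, where $c_*<N'\leq N$. The surplus increases, and $q$ equals $k+2N'+2$ or $k+2N'+3$. For large $N$ these values include an interval $[q_*,2q_*]$.
\end{proof}

\section{Generalized complex structures on indefinite manifolds}\label{S6}

We now prove Theorem \ref{main}. The necessity of an almost-complex structure is in \cite{Gu}. By Wu's theorem (see \cite{GS}), the canonical classes of almost-complex structures are the characteristic classes $K$ with $K^2=2\chi+3\sigma$. Their existence forces $b^+-b_1$ to be odd, and we assume this from now on.

Classes are taken modulo torsion. By the classification of indefinite forms, the intersection lattice splits off a hyperbolic plane, with basis $b,b'$ satisfying $b^2=b'^2=0$ and $b\cdot b'=1$. Let $\Lambda$ be its orthogonal complement. A characteristic class has the form $K=2xb+2yb'+K'$, with $K'$ characteristic in $\Lambda$. Wu's condition reads
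\begin{equation}\label{wu}
8xy=2\chi+3\sigma-K'^2 ,
\end{equation}
and the right side is divisible by $8$. Fix one characteristic $K_0\in\Lambda$. Represent $b$ by a connected surface of genus at least $g_*\geq2$ whose fundamental group surjects onto $\pi_1(M)$. In both cases below we construct a pleated structure to which Proposition \ref{convert} applies.

\subsection{The case $b^-\geq2$}
The splitting can be chosen so that $\Lambda$ contains a class $e$ with $e^2=-\nu$, where $\nu\in\{1,2\}$. The aim is to make $[C]$ congruent to $e$ modulo $b$.

\subsubsection*{Step 1: a first pleated structure}
Take three parallel copies of the surface representing $b$. Represent $b'$ and $b'+e$ by disjoint connected surfaces $S_1$ and $S_2$ of genus at least two, each of which meets each copy once. The union $\D$ is a configuration.

The numbers $K\cdot b$, $K\cdot b'$ and $K\cdot(b'+e)$ can be made large simultaneously. Indeed, for $K'=K_0-2te$ equation (\ref{wu}) becomes $xy=Q(t)$, where $Q$ is an integer-valued quadratic polynomial tending to $+\infty$. Take $x=Q(t_0)$ large, and then $t\equiv t_0\pmod{2x}$ much larger.

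By Lemma \ref{tubes} we can add tubes to $\D$ until every component satisfies the adjunction formula for $K$ and (i) holds. Theorem \ref{extend} with the ball seed gives a pleated structure $(\omega,C^0)$ in which $\D$ is symplectic, and
\[
[C^0]=c_0b+c_1b'+c_2(b'+e).
\]
Let $B$ be one of the three components in the class $b$. Choose a product neighborhood $D\times B$, and thin standard disc bundle neighborhoods $E_i\to S_i$ that extend $D\times\Delta_i$. The discs $\Delta_1$ and $\Delta_2$ lie in a larger disc $\Delta\subset B$.

We may assume that $C^0$ meets $D\times B$ in sheets $D\times\{pt\}$ outside $\Delta$, and meets each $E_i$ in fibers. The surfaces $\{u\}\times B$ will be called \emph{fibers of $D\times B$}. Fix a thin annulus $A\subset S_1$ around a nonseparating loop through $D$, disjoint from $C^0$. Everything added in Steps 2--4 is taken to be constant over $A$ in $E_1$, and over $A\cap D$ in $E_2$.

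\subsubsection*{Step 2: new sheets for $C_-$}
Let $j$ be a large multiple of $-\chi(S_1)$. Define the large integer $n$ by
\begin{equation}\label{balance}
-n\chi(S_1)-j(\nu+\chi(S_2))=2\nu j(j-1).
\end{equation}
Take $n$ disjoint sections of $E_1$. Take $j$ sections of $E_2$, any two of which meet in exactly $\nu$ points, all negative. Call these $n+j$ sections \emph{layers}.

A \emph{junction} is a small disc in $D$ together with two layers, each carrying a weight. The discs of different junctions are disjoint. There are two kinds.
\begin{itemize}
\item Each double point of two layers, placed over $D$, gives a junction with weights $(3,3)$.
\item We may also choose any two layers and a new disc, and give them the weights $(2,0)$.
\end{itemize}
We want the weights $t$ on each layer $\Sigma$ to satisfy
\begin{equation}\label{weights}
\sum(t-1)=\Sigma\cdot\Sigma-\chi(\Sigma).
\end{equation}
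There are $\nu j(j-1)/2$ junctions of the first kind, and each contributes $4$ to the sum of the left sides. By (\ref{balance}), the sum of (\ref{weights}) over all layers holds. A junction of the second kind moves one unit from one layer to another. So (\ref{weights}) can be arranged for every layer.

Delete from each layer its junction discs. Decompose the rest into pairs of pants and annuli, in such a way that $A$ is one of the annuli when the layer lies in $E_1$. Choose the pants $R_\alpha$ to be thin neighborhoods of graphs in general position in $S_i$, avoiding all the junction discs and $A$.

Now double each layer by a nearby parallel section. By (\ref{weights}), we can choose this section to meet the layer once negatively over each pair of pants, $t$ times positively over each junction disc of weight $t$, and nowhere else. Three local pictures occur.
\begin{itemize}
\item Two graphs over a pair of pants, with $\delta=-1$.
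\item Four graphs over a junction disc of the first kind, with $\delta=3+3-4=2$.
\item Four graphs over a junction disc of the second kind, with $\delta=2$.
\end{itemize}
Each satisfies the hypothesis of Proposition \ref{block}. In the first picture we retrivialize the normal bundle so that two of the boundary braids are trivial. Thus only three blocks are needed, and \emph{they do not depend on $j$}. Let $m_0$ bound the degrees of their positive braids.

Away from the pants and the junctions, the doubled layers are disjoint annuli. Once the blocks are inserted, they become annuli of $C_-$.

\subsubsection*{Step 3: new sheets for $C_+$}
Put
\[
m_1=2n-c_1-1,\qquad m_2=2j-c_2+1 .
\]
For large $j$ both exceed $2m_0+m_*$, and $2n\geq\ell$. We choose a section of $\Sym^{m_i}E_i$, constant over the junction discs.

Over each $R_\alpha$, some of its points are to lie in the thin subbundle around the layer and to extend the positive boundary braids of the block, in any way. The remaining points are to be distinct, and to avoid the subbundles and the doubled layers, except as required by a second overlapping block. This is possible because at most two of the $R_\alpha$ overlap, their union is a thickened graph, and configuration spaces are connected. The symmetric powers of a disc are contractible, so the section extends over $S_i$.

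Make the section generic. Replace each negative branch point by a positive one and a negative double point. Discard the parts inside the subbundles. What is left is a braided surface of degree $m_i$, which may have negative double points with itself and with the doubled layers.

Mark the following points of $S_i$: those under negative double points involving the new surface, one under each of its components, and one in each $R_\alpha$. We may choose them off all other pants. Apply to the whole picture an isotopy of $S_i$, fixed on $A$ and on the junction discs, that brings the marked points into $D$. Since isotopies are multiply transitive, we can also keep the fibers of $C^0$, and the marked points of the other surface, off the pants.

Shrinking the picture toward the zero section of $E_i$ is equivalent to enlarging the area of $S_i$. So Lemma \ref{insert} lets us insert all the pants blocks and make all the sheets symplectic.

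\subsubsection*{Step 4: the junctions}
Over a slightly smaller disc inside a junction disc, choose a subbundle of $D\times\Delta$ that contains the four relevant graphs and no other sheet. Over the surrounding annulus, replace the appropriate number of constant positive sheets by a braided surface that ends on the positive braid of the block. It exists because the symmetric powers of $\Delta$ are contractible.

Add to $\omega$ a large multiple of a bump form on the junction disc, pulled back to $D\times B$. This form is closed on $M$, and it keeps the existing sheets symplectic. Then insert the block by Lemma \ref{insert}.

\subsubsection*{Step 5: closing up}
The circles $\{u\}\times\partial D^2$ of every block can be placed over $D$ and off the other blocks. Close them up inside the fibers of $D\times B$.

Each remaining negative double point lies over $D$ and involves a sheet of $C_+$. Add the fiber through it to $C_+$, and apply Lemma \ref{absorb}. The fibers meet all the braided sheets positively, so this creates no new negative double points. Finally add a fiber through each component of the new $C_+$, so that the image of $C_+$ is connected.

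We now have a pleated structure with
\[
[C]\equiv(c_1+m_1-2n)b'+(c_2+m_2-2j)(b'+e)=e\pmod b .
\]
Hence $C\cdot C=-\nu$ and $C\cdot B=0$, and there is a station over $A$. Applying Proposition \ref{gain} repeatedly leaves $C\cdot C$ unchanged, while the surplus and $\int_C\omega$ tend to infinity. The copy of $B$ in $C_+$ carries $H_1(M)$ and has genus at least two. Lemma \ref{surplus} and Proposition \ref{convert} finish this case.

\subsection{The case $b^-=1$}
Now $\Lambda$ is nonzero and positive definite. Choose a nonzero $s\in\Lambda$, and take $x=-1$ and $K'=K_0+8ts$ in (\ref{wu}). As $t\to\infty$, both $K\cdot b=2y$ and $K\cdot s$ tend to infinity, and the parity of $y$ is constant.

Let $B$ be the surface representing $b$, stabilized so that its genus $g$ satisfies $g\equiv y+1\pmod2$. Represent $s$ by a connected surface $S$ disjoint from $B$. For large $t$ we have $K\cdot b=2g-2+4n$ with $n$ large. By Lemma \ref{tubes} we can also add tubes to $S$ so that it satisfies the adjunction formula, and so that (i) holds for $X_0=B\times D^2$ and $\D=S$.

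The foliation of $\partial X_0$ by copies of $B$ can be approximated by a contact structure \cite{ET}. This structure is weakly filled by the product form, and a given closed braid is transverse to it. In a local coordinate $w$ on $B$, consider the braided annulus $w^2=\epsilon(u^2-1/4)$, which meets $B$ twice. Make it constant over a small disc in $D^2$.

Let $P_-$ consist of $n$ parallel copies of this annulus. Let $P_+$ consist of $n-1$ further copies and one disc $\{pt\}\times D^2$. A thin neighborhood of a core circle that passes once over the small disc gives a station. Since $c_1(J_{P_-})\cdot B=2-2g-4n$, condition (ii) holds. Condition (iii) holds with $z=-b'$ and a multiple of $PD(b')$.

Theorem \ref{extend} gives a pleated structure with $C$ embedded, $C_+$ connected and $C\cdot B=-1$. Add to $C_+$ many push-offs of $S$ with only positive intersections. The surplus stays nonnegative, and we can achieve $C\cdot C\geq2q_*$ and $\int_C\omega>0$.

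Every integer $q\geq q_*$ is a sum of integers in $[q_*,2q_*]$. So Proposition \ref{gain} lowers $C\cdot C$ by $2q$ for any such $q$, without lowering the surplus or $\int_C\omega$. Choose $q$ so that $C\cdot C$ becomes $-1$ or $-2$. Lemma \ref{surplus} and Proposition \ref{convert} complete the proof of Theorem \ref{main}. \qed

\section{On further research}\label{S7}

The proof uses a class of square zero and an infinite supply of canonical classes. The first is missing for definite forms, and the second is generally missing in rank two.

\begin{question}
Which almost-complex $4$-manifolds with definite intersection form, or with $b^+=b^-=1$, are generalized complex?
\end{question}

\begin{question}
For the manifolds of Theorem \ref{main}, how small can the largest genus of a type change locus be made?
\end{question}

\end{document}
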